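\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbf{C}}
\newcommand{\D}{\mathbf{D}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\p}{\mathbf{P}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\SLE}{\mathrm{SLE}}
\newcommand{\CLE}{\mathrm{CLE}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\ol}{\overline}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Uniformization and welding of CLE carpets]{Uniformization and welding of \\ conformal loop ensemble carpets}
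\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that for every $\kappa\in(8/3,4]$ the carpet of a conformal loop ensemble ($\CLE_\kappa$) can a.s.\ be mapped onto a round carpet by a homeomorphism which is absolutely continuous on lines, and that this map is unique up to a M\"obius transformation. It is the limit of the Koebe maps of the finitely connected approximations to the carpet, in whatever order the loops are added. This completes the solution of a uniformization problem of Rohde and Werness, for which Ntalampekos had constructed a map that was not known to be injective or unique. We also show that the $\CLE_\kappa$ is recovered from its round carpet by conformally welding a disk into each hole, although the carpet is not conformally removable. In particular, the corresponding welding of infinitely many Liouville quantum gravity disks is well-defined. Both theorems are deduced from a deterministic statement about carpets.
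\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview}

Let $D_1,\ldots,D_n$ be disjoint closed Jordan domains in the unit disk $\D$. By a theorem of Koebe, the domain $\D\setminus\bigcup_k D_k$ can be mapped conformally onto a domain bounded by circles, and the map is unique up to a M\"obius transformation. Comparing it with the Riemann map of each $D_k$ gives $n$ circle homeomorphisms. The problem of \emph{conformal welding} is to recover the $D_k$ from the circle domain and these homeomorphisms. This article concerns the case in which there are infinitely many $D_k$ and their union is dense, so that what remains of $\D$ is a Sierpi\'nski carpet. There are then three questions. (i) Does the carpet have a conformal model bounded by circles? (ii) Is the model unique? (iii) Do the model and the circle homeomorphisms determine the carpet? We will answer all three for the carpet of a conformal loop ensemble.

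Random weldings arise when Liouville quantum gravity (LQG) surfaces are glued along their boundaries, in which case the interface is a Schramm-Loewner evolution ($\SLE$) \cite{She16,DMS}. Their uniqueness is by now well studied. Recall that a compact set is \emph{conformally removable} if every homeomorphism of the sphere which is conformal off the set is M\"obius. $\SLE_\kappa$ is removable for $\kappa<4$ by \cite{RS,JS}. McEnteggart, Miller and Qian \cite{MMQ} proved that for every $\kappa\in(0,8)$ the welding is unique within a class of curves defined by geometric conditions. Removability was later established for $\kappa=4$ and for a range of $\kappa\in(4,8)$ by Kavvadias, Miller and Schoug \cite{KMS1,KMS2}, and disproved for $\kappa$ close to $8$ by Liu and Zhuang \cite{LZ}.

The conformal loop ensemble $\CLE_\kappa$ with $\kappa\in(8/3,4]$ is the canonical conformally invariant collection of disjoint simple loops in $\D$ \cite{She09,SW}. Each loop locally looks like an $\SLE_\kappa$. The points which are not surrounded by a loop form the \emph{$\CLE_\kappa$ carpet}. The possibility of extending the uniqueness of welding to $\CLE$ is raised in \cite{MMQ}, but there is a new difficulty. A carpet has many points which lie on none of its loops, and it is never conformally removable \cite{Nta21}. One therefore has to specify a conformal structure on the carpet itself, which is a set with no interior and no area. This leads back to questions (i) and (ii).

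For deterministic carpets, the basic result is due to Bonk \cite{Bonk}: if the boundary curves are uniform quasicircles and are uniformly relatively separated, then a quasiconformal map takes them all to circles. When the carpet has zero area, its restriction to the carpet is unique up to a M\"obius transformation \cite{BKM}. No quasisymmetric map can do this for $\CLE$ \cite{CLM}. The question of uniformizing $\CLE$ carpets by round ones is due to Rohde and Werness (see \cite{Nta23}). The strongest result that we know of is by Ntalampekos \cite{Nta23}. He showed that any packing whose diameters are square-summable, and hence the $\CLE$ carpet, is the image of a packing by round disks under a \emph{packing-conformal} map. This map is obtained as a subsequential limit and is continuous and surjective, but in general it may collapse continua to points. To our knowledge it has remained open whether, for $\CLE$, there is a homeomorphism, whether it is unique, and whether the approximations converge. See \cite{Nta26} for a survey of planar uniformization problems.

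\subsection{Main results}

By a \emph{carpet} we mean a set
\[ S=\ol\D\setminus\bigcup_{k\ge1}\inte D_k \]
with empty interior, where the \emph{holes} $D_1,D_2,\ldots$ are disjoint closed Jordan domains in $\D$ whose diameters tend to $0$. We put $D_0=\wh\C\setminus\D$, which does not count as a hole, and $S^\circ=S\setminus\bigcup_{k\ge0}\partial D_k$. A carpet is \emph{round} if its holes are Euclidean disks. A \emph{rounding} of $S$ is an orientation-preserving homeomorphism of $\ol\D$ which takes $S$ to a round carpet. An \emph{automorphism} is a M\"obius transformation which preserves $\D$.

All carpets are homeomorphic \cite{Why}, so we need a way of singling out the conformal roundings. On a set of zero area the Cauchy-Riemann equations say nothing, and what is left of the analytic definition of conformality is absolute continuity on lines. We say that a homeomorphism $f$ of $\ol\D$ is \emph{ACL on $S$} if $f(\ell\cap S)$ has zero length for a.e.\ horizontal and a.e.\ vertical line $\ell$. This property depends only on $f|_S$. If $S$ has zero area, then every quasiconformal map has it.

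For a finite set $I\subseteq\N=\{1,2,\ldots\}$, let $\Omega_I=\D\setminus\bigcup_{k\in I}D_k$. The \emph{Koebe map} $f_I$ is the conformal map from $\Omega_I$ onto $\D$ minus finitely many round disks which takes $\partial\D$ to $\partial\D$ and fixes $1,i,-1$. It extends to a homeomorphism between the closures, so it is defined on $S$. An \emph{exhaustion} is an increasing sequence of finite sets with union $\N$.

\begin{theorem}\label{thm:unif}
Fix $\kappa\in(8/3,4]$ and let $S$ be the carpet of a $\CLE_\kappa$ in $\D$. There a.s.\ exists a rounding $f$ of $S$ with the following properties.
\begin{enumerate}[(i)]
\item For every exhaustion $(I_n)$, the Koebe maps $f_{I_n}$ converge to $f$ uniformly on $S$.
\item The round carpet $f(S)$ has zero area.
\item For every rounding $g$ of $S$, the following are equivalent:
\begin{enumerate}[(a)]
\item $g$ is ACL on $S$;
\item $g^{-1}$ is ACL on $g(S)$;
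\item $g=m\circ f$ on $S$ for some automorphism $m$.
\end{enumerate}
\end{enumerate}
\end{theorem}

We call $f$ the \emph{uniformization} of $S$. By (i), the round carpet $f(S)$, viewed modulo automorphisms, is a measurable function of the $\CLE$ and is unchanged when $S$ is replaced by its image under an automorphism. The next theorem says that it is all that has to be added to the welding homeomorphisms of the loops.

\begin{theorem}\label{thm:weld}
Fix $\kappa,\wt\kappa\in(8/3,4]$. Let $S$, $\wt S$ be the carpets of a $\CLE_\kappa$ and a $\CLE_{\wt\kappa}$ in $\D$, coupled in an arbitrary way, and let $f$, $\wt f$ be their uniformizations. The following holds a.s. Suppose that $\varphi$ is a homeomorphism of $\ol\D$ which is conformal on $\D\setminus S$, that $\varphi(S)=\wt S$, and that $\wt f\circ\varphi=m\circ f$ on $S$ for some automorphism $m$. Then $\varphi$ is an automorphism.
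\end{theorem}

To phrase this in terms of welding, let $\psi_k\colon\ol\D\to D_k$ be Riemann maps and let $w_k=f\circ\psi_k|_{\partial\D}$. If two $\CLE$ carpets have the same round carpet and the same homeomorphisms $w_k$, then the maps $\wt f^{-1}\circ f$ on $S$ and $\wt\psi_k\circ\psi_k^{-1}$ on $D_k$ fit together into a homeomorphism $\varphi$ as in Theorem~\ref{thm:weld}. Hence $S$ is a.s.\ determined by $f(S)$ and $(w_k)$.

Both theorems are instances of a deterministic result. For $x\in\C$ and $r>0$, let
\[ A(x,r)=\{z: r\le|z-x|\le4r\},\qquad
\CE(x,r)=\sum_{k\ge1\,:\,D_k\cap A(x,r)\ne\emptyset}\min\Big(1,\frac{\diam D_k}{r}\Big)^2 . \]
We will use the following hypotheses on a carpet $S$.

\begin{enumerate}
\item[\textbf{H1}] \textbf{Square-summable holes.} The area of $S$ is zero and $\sum_{k\ge1}(\diam D_k)^2<\infty$.
\item[\textbf{H2}] \textbf{Many good scales at every point.} For every $x\in S$ there exists $M\ge1$ such that the set $\{j\in\N:\CE(x,2^{-j})\le M\}$ has positive upper density.
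\item[\textbf{H3}] \textbf{Regular loops.} For each $k\ge1$ there exists $p<2$ such that the curve $\partial D_k$ has locally finite $p$-variation outside of a finite set of points.
\end{enumerate}

\begin{theorem}\label{thm:general}
The conclusion of Theorem~\ref{thm:unif} holds for every carpet which satisfies H1 and H2. The conclusion of Theorem~\ref{thm:weld} holds for every pair of carpets which satisfy H1, H2 and H3.
\end{theorem}

Hypothesis H2 plays a role similar to the bound on annulus crossings in \cite{MMQ}. It puts no restriction on the shape of any one hole or on the distance between any two. It is important that it holds at \emph{every} point of $S$, since a single exceptional point could be blown up to a continuum by the Koebe maps. We do not identify the law of the round carpet $f(S)$, and we do not treat $\kappa>4$, where the loops touch each other.

Let us indicate which ideas are borrowed. Our length-area estimates are a form of Schramm's transboundary extremal length \cite{Sch}, and the compactness argument follows the scheme of \cite{Sch,Bonk,Nta23}. For uniqueness we use the fixed point index of He and Schramm \cite{HS}, which was applied to quasisymmetric maps between round carpets by Merenkov \cite{Mer}. The main new step is to show that the joint graph of two ACL maps over the carpet has zero two-dimensional measure. Once this is known, the index argument needs no conformality or quasisymmetry.

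\subsection{Outline}

Section~\ref{sec:lqg} explains what Theorem~\ref{thm:weld} says about LQG, and is not used elsewhere. Theorem~\ref{thm:general} is proved in Section~\ref{sec:det}, which involves no probability. In Section~\ref{sec:cle} we use the Brownian loop soup to verify that $\CLE$ carpets a.s.\ satisfy the hypotheses, which gives Theorems~\ref{thm:unif} and~\ref{thm:weld}.

\section{An application to Liouville quantum gravity}\label{sec:lqg}

Fix $\kappa\in(8/3,4)$ and $\gamma=\sqrt\kappa$. A $\gamma$-LQG surface is described by a domain together with a form $h$ of the Gaussian free field. It carries an area measure $\mu_h$ and a length measure along its boundary and along independent $\SLE_\kappa$-type curves. Two such surfaces are equivalent if they are related by a conformal change of coordinates, and these measures are preserved by the equivalence \cite{She16,DMS}.

Let $(\D,h)$ be an embedding of a quantum disk and let $S$ be the carpet of an independent $\CLE_\kappa$. Miller, Sheffield and Werner \cite{MSW} showed that the surfaces parameterized by the holes are conditionally independent quantum disks given their boundary lengths. Let $\nu_k$ be the length measure on $\partial D_k$. It is finite, has no atoms and has full support. Sample a point $x_k$ from $\nu_k$ and let $\mathcal D_k$ be the marked quantum surface $(D_k,h,x_k)$. We index the holes by decreasing radius of $f(D_k)$, with ties broken according to the centers.

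\begin{corollary}\label{cor:lqg}
The pair $(S,\mu_h)$ is a.s.\ determined by the sequence
\[ \big(f(D_k),\ f_*\nu_k,\ f(x_k),\ \mathcal D_k\big)_{k\ge1}. \]
\end{corollary}

\begin{proof}
Let $(S,h)$ and $(\wt S,\wt h)$ be conditionally independent samples given this sequence. The map $\wt f^{-1}\circ f$ takes $\partial D_k$ to $\partial\wt D_k$ and preserves the orientation, the length measure and the marked point. The same is true of the conformal map $D_k\to\wt D_k$ which realizes the equivalence of the two marked surfaces. The two maps therefore agree on $\partial D_k$. Since the diameters of the holes tend to $0$, these maps define a homeomorphism $\varphi$ of $\ol\D$. By Theorem~\ref{thm:weld} it is an automorphism, and it is the identity because it fixes $1,i,-1$. Thus $S=\wt S$ and $\mu_h=\mu_{\wt h}$ in every hole. The carpet has zero Lebesgue measure and is independent of the field, so neither measure charges it.
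\end{proof}

In words, one recovers the decorated surface by gluing each quantum disk into its hole of the round carpet according to boundary length.

\section{Proof of Theorem~\ref{thm:general}}\label{sec:det}

We write $B(z,r)$ for the open disk of radius $r$ about $z$, and $Q(z,r)$ for the closed axis-parallel square of side $2r$ centered at $z$. Hausdorff measures are denoted by $\CH^1$ and $\CH^2$. In this section $C$ is an absolute constant which may change from line to line.

Two elementary facts will be used repeatedly. First, if a connected set $\Gamma\subseteq\C$ is covered by a set $N$ and countably many sets $E_i$, then
\begin{equation}\label{eq:proj}
\diam\Gamma\le\CH^1(N)+\sum_i\diam E_i ,
\end{equation}
as one sees by projecting onto lines. Second, if $B_k$ are round disks with disjoint interiors, then
\begin{equation}\label{eq:pack}
\sum_{k\,:\,B_k\cap\ol{B(y,4r)}\ne\emptyset}\min\Big(1,\frac{\diam B_k}{r}\Big)^2\le100 .
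\end{equation}
Indeed, each disk in the sum contains a disk of diameter $\min(r,\diam B_k)$ which lies in $\ol{B(y,5r)}$. In particular, a round carpet of zero area satisfies H1 and H2.

\subsection{Outline of the proof}

We first extend each Koebe map to a homeomorphism of $\ol\D$. Fix homeomorphisms $\psi_k\colon\ol\D\to D_k$. For $k\in I$, let $c$ be the center of the circle $f_I(\partial D_k)$ and set
\begin{equation}\label{eq:cone}
f_I(\psi_k(tu))=c+t\big(f_I(\psi_k(u))-c\big),\qquad t\in[0,1],\ u\in\partial\D .
\end{equation}
When convenient, we extend homeomorphisms of $\ol\D$ radially to homeomorphisms of $\wh\C$ which fix $\infty$.

The theorem follows from four propositions. The first two give existence.

\begin{proposition}\label{prop:limit}
Suppose that $S$ satisfies H1 and H2 and that $(I_n)$ is an exhaustion. Then a subsequence of $(f_{I_n})$ converges uniformly on $\ol\D$ to a rounding $f$ of $S$. For every automorphism $m$, the map $(m\circ f)^{-1}$ is ACL on $m(f(S))$.
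\end{proposition}

\begin{proposition}\label{prop:inverse}
Let $X$ be a round carpet with holes $B_k$. Let $u$ be a homeomorphism of $\ol\D$ which is ACL on $X$ and satisfies $\sum_k(\diam u(B_k))^2<\infty$. Then $u^{-1}$ is ACL on $u(X)$.
\end{proposition}

The other two give uniqueness.

\begin{proposition}\label{prop:graph}
Suppose that $S$ satisfies H1 and H2. Let $f,g$ be homeomorphisms of $\ol\D$ which are ACL on $S$ and satisfy $\sum_k(\diam f(D_k)+\diam g(D_k))^2<\infty$. Then
\[ \CH^2\big(\{(f(x),g(x)):x\in S^\circ\}\big)=0 . \]
\end{proposition}

\begin{proposition}\label{prop:degree}
\begin{enumerate}[(i)]
\item Let $f,g$ be roundings of a carpet $S$ such that $\{(f(x),g(x)):x\in S\}$ is $\CH^2$-null. Then $g=m\circ f$ on $S$ for some automorphism $m$.
\item Let $K\subseteq\ol\D$ be a compact set with empty interior which contains $\partial\D$. Let $\varphi$ be a homeomorphism of $\ol\D$ which is conformal on $\D\setminus K$. If $\{(x,\varphi(x)):x\in K\}$ is $\CH^2$-null, then $\varphi$ is an automorphism.
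\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:general}, assuming the propositions]
Suppose that $S$ satisfies H1 and H2, and let $f$ be a limit given by Proposition~\ref{prop:limit}. We start with assertion (iii) of Theorem~\ref{thm:unif}. Proposition~\ref{prop:limit} shows that (c) implies (b), and Proposition~\ref{prop:inverse} with $u=g^{-1}$ shows that (b) implies (a). In particular, $f$ is ACL on $S$.

Now let $g$ satisfy (a). The holes of a round carpet have square-summable diameters, so Proposition~\ref{prop:graph} applies to $f$ and $g$. For each $k\ge0$, both maps parameterize a circle monotonically on $\partial D_k$, so $(f,g)(\partial D_k)$ is a rectifiable curve. Hence $(f,g)(S)$ is $\CH^2$-null, and Proposition~\ref{prop:degree}(i) gives (c).

Taking $g=f$ in the last paragraph shows that $f(S)$ has zero area, which is (ii). Every subsequence of an exhaustion has, by Proposition~\ref{prop:limit}, a further subsequence along which the Koebe maps converge to a rounding which satisfies (b). This limit is equal to $m\circ f$ on $S$, and $m$ is the identity because it fixes $1,i,-1$. This proves (i).

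Finally, suppose that $S$ and $\wt S$ satisfy H1--H3 and that $\varphi$, $m$ are as in Theorem~\ref{thm:weld}. The round carpet $X=f(S)$ has zero area, so it satisfies H1 and H2. By (iii), the maps $f^{-1}$ and $\wt f^{-1}\circ m$ are both ACL on $X$. Proposition~\ref{prop:graph}, applied to $X$ and these two maps, shows that the graph of $\varphi$ over $S^\circ$ is $\CH^2$-null. The graph over $\partial\D$ is rectifiable. For $k\ge1$, the map $\varphi$ takes $\partial D_k$ homeomorphically onto a loop of $\wt S$. By H3 for both carpets, the graph over $\partial D_k$ consists of finitely many points and countably many arcs of finite $p$-variation, for some $p<2$. Such an arc has finite $\CH^p$-measure and so is $\CH^2$-null. Proposition~\ref{prop:degree}(ii) with $K=S$ completes the proof.
\end{proof}

\subsection{Limits of the Koebe maps}

In this subsection we prove Proposition~\ref{prop:limit}. We write $f_n=f_{I_n}$, $\Omega_n=\Omega_{I_n}$, $B_k^n=f_n(D_k)$, and
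\[ \tau_K=\Big(\sum_{k>K}(\diam D_k)^2\Big)^{1/2}. \]
By H1, $\area(\Omega_n)\to0$ and $\tau_K\to0$. If $\gamma\subseteq\D$ is a segment, a circular arc or a circle, then \eqref{eq:proj} gives
\begin{align}
\diam f_n(\gamma)&\le\int_{\gamma\cap\Omega_n}|f_n'|\,|dz|+\sum_{k\in I_n:\,D_k\cap\gamma\ne\emptyset}\diam B_k^n, \label{eq:fwd}\\
\diam f_n^{-1}(\gamma)&\le\int_{\gamma\cap f_n(\Omega_n)}|(f_n^{-1})'|\,|dz|+\sum_{k\in I_n:\,B_k^n\cap\gamma\ne\emptyset}\diam D_k. \label{eq:bwd}
\end{align}

\begin{lemma}\label{lem:equi}
The maps $f_n|_S$ are equicontinuous.
\end{lemma}

\begin{proof}
Fix $x\in S$ and $\eps\in(0,1/2)$, and let $M$ be as in H2. If $x\in\partial D_k$ for some $k\ge0$, we call this index $k_0$ and consider only those $n$ for which $k_0\in I_n\cup\{0\}$. This discards finitely many $n$. If $x\in S^\circ$, then references to $k_0$ should be ignored.

Given $N\in\N$, choose radii $r_1>\cdots>r_N$ with $\CE(x,r_i)\le M$ so that the annuli $A(x,r_i)$ are disjoint and no hole other than $D_{k_0}$ meets two of them. This can be done inductively: only finitely many holes meet both $A(x,r_i)$ and $B(x,r_i/2)$, and each of them other than $D_{k_0}$ is at a positive distance from $x$. We take $r_1<1/8$ so small that $D_{k_0}\not\subseteq\ol{B(x,4r_1)}$ and, if $x\in\D$, so that $\ol{B(x,4r_1)}\subseteq\D$.

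Let $L_n(s)$ be the right side of \eqref{eq:fwd} for $\gamma=\partial B(x,s)$, with the term $k=k_0$ omitted. Let $U_i$ be the union of $A(x,r_i)\cap\Omega_n$ and the holes $D_k$, $k\in I_n\setminus\{k_0\}$, which meet $A(x,r_i)$. The set of $s\in[r_i,2r_i]$ for which $D_k$ meets $\partial B(x,s)$ has measure at most $\min(r_i,\diam D_k)$, and $(\diam B_k^n)^2=(4/\pi)\area(B_k^n)$ for $k\in I_n$. The Cauchy-Schwarz inequality therefore gives
\[ \frac1{r_i}\int_{r_i}^{2r_i}L_n(s)\,ds\le CM^{1/2}\area(f_n(U_i))^{1/2}. \]
The sets $U_i$ are disjoint, so $\area(f_n(U_i))\le\pi/N$ for some $i$. If $N$ is large enough in terms of $M$ and $\eps$, then for each $n$ there is an $s\in[r_N,2r_1]$ with $L_n(s)\le\eps$. By \eqref{eq:fwd}, every connected subset of $\D\cap\partial B(x,s)$ which avoids $D_{k_0}$ then has an image of diameter at most $\eps$. We consider three cases.

If $x\in S^\circ$, then the Jordan curve $f_n(\partial B(x,s))$ has diameter at most $\eps$. Hence so does $f_n(B(x,r_N))$.

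Suppose that $k_0\ge1$, and let $O=\wh\C\setminus D_{k_0}$. As $O$ is a Jordan domain, there exists $r'>0$, not depending on $n$, such that $O\cap B(x,r')$ lies in a single component $O'$ of $O\cap B(x,r_N)$. One of the arcs $\gamma$ of $O\cap\partial B(x,s)$ separates $O'$ from $\infty$ in $O$ (see \cite[Section~2.4]{Pom}). Its image is contained in $\ol{B(q,\eps)}$, where $q\in\partial B^n_{k_0}$ is an endpoint of $f_n(\gamma)$. The complement of $B_{k_0}^n\cup\ol{B(q,\eps)}$ is connected, contains $\infty$ and misses $f_n(\gamma)$. It therefore misses $f_n(O')$, so $f_n(O')\subseteq\ol{B(q,\eps)}$. It follows that $\diam f_n(S\cap B(x,r'))\le2\eps$.

Suppose that $k_0=0$. The image of $\gamma=\D\cap\partial B(x,s)$ is a crosscut of $\D$ which is contained in $\ol{B(q,\eps)}$ for some $q\in\partial\D$. One of its two sides is contained in this disk. The side $f_n(\D\setminus\ol{B(x,s)})$ has two of the points $1,i,-1$ on its boundary, so it must be the other one. Hence $\diam f_n(\ol\D\cap B(x,r_N))\le2\eps$.
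\end{proof}

We pass to a subsequence along which $f_n$ converges uniformly on $S$ to a continuous map $f$. For $k\ge1$, the disks $B_k^n$ then converge to a closed disk $B_k$, which is possibly a point, and $f(\partial D_k)=\partial B_k$. Put $B_0=B_0^n=D_0$. The interiors of the $B_k$ are disjoint from each other and from $f(S)$.

\begin{lemma}\label{lem:inj}
The map $f$ is injective on $S$.
\end{lemma}

\begin{proof}
Suppose that $f(x)=f(x')=y$. Call $k\ge0$ \emph{special} if $B_k$ is not a point and $y\in\partial B_k$. There are at most two special indices. If $k$ is not special, then either $B_k=\{y\}$ or $y\notin B_k$.

Fix $\eps>0$ and choose $K$ with $\tau_K\le\eps$. Choose $\rho\in(0,1/4)$ so that $2\rho$ is less than the radius of every special disk, and so that the annulus $\{w:\rho\le|w-y|\le2\rho\}$ misses $B_k$ for every non-special $k\le K$. For large $n$, this annulus also misses the corresponding $B_k^n$, each of the circles $\partial B(y,s)$ with $s\in[\rho,2\rho]$ crosses $\partial B_k^n$ for every special $k$, and $f_n(x),f_n(x')\in B(y,\rho)$.

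Let $L_n'(s)$ be the right side of \eqref{eq:bwd} for $\gamma=\partial B(y,s)$, with the special indices omitted. By the Cauchy-Schwarz inequality and \eqref{eq:pack},
\[ \frac1\rho\int_\rho^{2\rho}L_n'(s)\,ds\le C\big(\area(\Omega_n)^{1/2}+\tau_K\big). \]
So for large $n$ there is an $s\in[\rho,2\rho]$ with $L_n'(s)\le C\eps$. Every connected subset of $\partial B(y,s)$ which avoids the special $B_k^n$ lies in $\D$, and its preimage under $f_n$ has diameter at most $C\eps$.

If no index is special, then $f_n^{-1}(\partial B(y,s))$ is a Jordan curve of diameter at most $C\eps$ which surrounds $x$ and $x'$. Thus $|x-x'|\le C\eps$.

If two indices $k,l$ are special, then an open arc of $\partial B(y,s)$ joins $B_k^n$ to $B_l^n$ and avoids both. Thus $\dist(D_k,D_l)\le C\eps$, which is impossible for small $\eps$.

Suppose that exactly one index $k$ is special, and let $R=B(y,s)\setminus B_k^n$. The preimage of $\partial B(y,s)\setminus B_k^n$ is a crosscut of the Jordan domain $\wh\C\setminus D_k$ of diameter at most $C\eps$. One of its two sides has diameter at most $\omega(\eps)$, where $\omega$ depends only on $D_k$ and $\omega(\eps)\to0$ as $\eps\to0$. One side is $f_n^{-1}(R)$. The other side contains $\infty$ if $k\ge1$, and has two of $1,i,-1$ on its boundary if $k=0$. So for small $\eps$ the small side is $f_n^{-1}(R)$. Its closure contains $x$ and $x'$, so $|x-x'|\le\omega(\eps)$.

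Letting $\eps\to0$ gives $x=x'$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:limit}]
By Lemma~\ref{lem:inj}, the $B_k$ with $k\ge1$ are disjoint disks of positive radius in $\D$. Extend $f$ to the holes by the formula \eqref{eq:cone}. The extension is injective, and $f_n\to f$ uniformly on each hole. Lemma~\ref{lem:equi} shows that $\sup_n\diam f_n(D_k)=\sup_n\diam f_n(\partial D_k)\to0$ as $k\to\infty$. Hence $f_n\to f$ uniformly on $\ol\D$. It follows that $f$ is an orientation-preserving homeomorphism of $\ol\D$, so a rounding of $S$, and that $f_n^{-1}\to f^{-1}$ uniformly.

It remains to prove the ACL property. The argument does not use the normalization of $f_n$ and applies equally to $m\circ f_n$, so we take $m$ to be the identity. We treat horizontal lines, the vertical case being the same. Let $\ell_t$ be the horizontal line at height $t$, and set
\[ R_{n,K}(t)=\int_{\ell_t\cap f_n(\Omega_n)}|(f_n^{-1})'|\,|dz|+\sum_{k\in I_n,\ k>K:\ B_k^n\cap\ell_t\ne\emptyset}\diam D_k . \]
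Since $\sum_{k\in I_n}(\diam B_k^n)^2\le4$, we have $\int R_{n,K}(t)\,dt\le(\pi\area(\Omega_n))^{1/2}+2\tau_K$. The function $R_K=\liminf_nR_{n,K}$ decreases with $K$, and by Fatou's lemma its integral is at most $2\tau_K$. Hence $R_K(t)\to0$ for a.e.\ $t$.

Fix such a $t$ for which $\ell_t$ is not tangent to any $B_k$. The set $(\ell_t\cap\D)\setminus(B_1\cup\cdots\cup B_K)$ is a finite union of open intervals $J_i$. Choose closed segments $\gamma_i\subseteq J_i$. For large $n$, they miss $B_1^n,\ldots,B_K^n$, and any two of them are separated in $\ell_t$ by one of these disks. By convexity, no other disk $B_k^n$ with $k\in I_n$ can then meet two of them. Thus \eqref{eq:bwd} gives $\sum_i\diam f_n^{-1}(\gamma_i)\le R_{n,K}(t)$. Letting $n\to\infty$ and then $\gamma_i\uparrow J_i$, we obtain
\[ \sum_i\diam f^{-1}(J_i)\le R_K(t). \]
The $J_i$ cover all but finitely many points of $\ell_t\cap f(S)$. Letting $K\to\infty$ shows that $f^{-1}(\ell_t\cap f(S))$ has zero length.
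\end{proof}

\subsection{Oscillation on squares}

Suppose that $u$ is a homeomorphism of $\ol\D$ which is ACL on a carpet $S$, and that $Q(x,2r)\subseteq\D$. For a.e.\ $s\in[r,2r]$ the set $u(S\cap\partial Q(x,s))$ has zero length. A Jordan domain has the same diameter as its boundary, so \eqref{eq:proj} gives
\begin{equation}\label{eq:square}
\diam u(Q(x,s))\le\sum_{k\,:\,D_k\cap\partial Q(x,s)\ne\emptyset}\diam u(D_k)\qquad\text{for a.e.\ }s\in[r,2r].
\end{equation}
Note also that the set of $s\in[r,2r]$ for which $D_k$ meets $\partial Q(x,s)$ has measure at most $\min(r,\diam D_k)$. Propositions~\ref{prop:inverse} and~\ref{prop:graph} both follow from these two observations. The first is a coarea estimate, and related statements about level sets on carpets appear in \cite{Nta20}.

\begin{proof}[Proof of Proposition~\ref{prop:inverse}]
Fix $K$ and a compact set $P\subseteq X$ which misses $\partial\D$ and $B_1,\ldots,B_K$. For small $\delta>0$, let $Y$ be the set of $y\in\delta\Z^2$ such that $Q(y,\delta)$ meets $P$. Averaging \eqref{eq:square} over $s\in[\delta,2\delta]$ gives, for $y\in Y$,
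\[ \delta\diam u(Q(y,\delta))\le\sum_{k>K\,:\,B_k\cap Q(y,2\delta)\ne\emptyset}\min(\delta,\diam B_k)\diam u(B_k). \]
Since $Q(y,2\delta)$ meets $X$, it meets $\partial B_k$ whenever it meets $B_k$. For a given $k$, this happens for at most $C(1+\delta^{-1}\diam B_k)$ values of $y$. Hence
\[ \sum_{y\in Y}\delta\diam u(Q(y,\delta))\le C\sum_{k>K}\diam B_k\diam u(B_k)=:C\sigma_K , \]
and $\sigma_K\to0$ by the Cauchy-Schwarz inequality.

Let $N_\delta(t)$ be the number of $y\in Y$ for which $Q(y,\delta)$ meets the level set $\{\re u=t\}$. Then $\int\delta N_\delta(t)\,dt\le C\sigma_K$ and $\CH^1(P\cap\{\re u=t\})\le3\liminf_{\delta\to0}\delta N_\delta(t)$. Apply Fatou's lemma and let $P$ increase to $X\setminus(\partial\D\cup B_1\cup\cdots\cup B_K)$, which contains $X^\circ$. This yields
\[ \int\CH^1(X^\circ\cap\{\re u=t\})\,dt\le C\sigma_K \]
for every $K$, so the integral vanishes. The level sets are disjoint, so only countably many of them meet one of the boundary circles of $X$ in a set of positive length. Thus $u^{-1}(\ell\cap u(X))$ has zero length for a.e.\ vertical line $\ell$. Horizontal lines are treated in the same way.
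\end{proof}

In the next proof, the use of scales at which an auxiliary measure is doubling is modelled on proofs of Lusin's condition (N) for Sobolev maps \cite{MM}. The additional difficulty is that a large hole contributes to \eqref{eq:square} for many disjoint squares.

\begin{proof}[Proof of Proposition~\ref{prop:graph}]
Let $\Phi=(f,g)$ and $m_k=\diam f(D_k)+\diam g(D_k)$. Pick $z_k\in\inte D_k$, and let $\nu$ be the sum of Lebesgue measure on $\D$ and $\sum_km_k^2\delta_{z_k}$. Then $\nu$ is a finite measure and $\nu(S)=0$. We abbreviate $\nu(x,r)=\nu(\ol{B(x,r)})$.

\emph{Step 1: choice of scales.} Fix $x\in S^\circ$. Since $\nu(x,r)\ge\pi r^2$ for small $r$, a telescoping sum gives
\[ \sum_{j=1}^n\log\frac{\nu(x,2^{-j+2})}{\nu(x,2^{-j-3})}\le10n\log2+O(1). \]
All of the terms are non-negative. So the set of $j$ for which the ratio exceeds $\Lambda$ has upper density at most $10\log2/\log\Lambda$. Comparing with H2 for large $\Lambda$, we find an integer $M=M(x)$ and arbitrarily small $r$ such that
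\begin{equation}\label{eq:goodscale}
\CE(x,r)\le M\qquad\text{and}\qquad\nu(x,4r)\le M\nu(x,r/8).
\end{equation}

\emph{Step 2: a dichotomy.} Let $r$ be a small radius which satisfies \eqref{eq:goodscale}. Call a hole \emph{small} if its diameter is at most $r$ and \emph{large} otherwise. A hole which meets $\partial Q(x,s)$ for some $s\in[r,2r]$ meets $A(x,r)$. At most $M$ such holes are large, and the small ones lie in $\ol{B(x,4r)}$. By the Cauchy-Schwarz inequality,
\[ \frac1r\int_r^{2r}\sum_{D_k\text{ small},\ D_k\cap\partial Q(x,s)\ne\emptyset}m_k\,ds\le\CE(x,r)^{1/2}\nu(x,4r)^{1/2}. \]
Applying \eqref{eq:square} to $f$ and $g$, we obtain $s\in[r,2r]$ such that
\[ \diam\Phi(Q(x,s))\le M\big(\nu(x,4r)^{1/2}+m^*\big). \]
Here $m^*$ is the maximum of $m_k$ over the large holes which meet $\partial Q(x,s)$, or $0$ if there are none.

If $m^*\ge\nu(x,4r)^{1/2}$ and the maximum is attained at $k$, then, since $D_k$ meets $Q(x,s)$,
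\begin{equation}\label{eq:shadow}
|\Phi(x)-\Phi(z_k)|\le3Mm_k .
\end{equation}
Otherwise, by \eqref{eq:goodscale},
\begin{equation}\label{eq:vitali}
\big(\diam\Phi(\ol{B(x,r)})\big)^2\le4M^3\nu(x,r/8).
\end{equation}
The point $x$ is at a positive distance from each hole, so a given $k$ cannot arise in \eqref{eq:shadow} for arbitrarily small $r$. We conclude that $S^\circ\subseteq\bigcup_M(F_M\cup G_M)$. Here $F_M$ is the set of $x\in S^\circ$ for which \eqref{eq:shadow} holds for infinitely many $k$, and $G_M$ is the set of $x\in S^\circ$ for which \eqref{eq:vitali} holds for arbitrarily small $r$.

\emph{Step 3: covering.} For every $K$, the set $\Phi(F_M)$ is covered by the balls of radius $3Mm_k$ about $\Phi(z_k)$ with $k>K$. As $\sum_km_k^2<\infty$, it is $\CH^2$-null.

Given $\eps>0$, choose an open set $O\supseteq S$ with $\nu(O)<\eps$. For each $x\in G_M$, choose $r$ satisfying \eqref{eq:vitali} with $\ol{B(x,r)}\subseteq O\cap\D$. By the $5r$-covering lemma, there are countably many of these pairs $(x_i,r_i)$ such that the disks $\ol{B(x_i,r_i/8)}$ are disjoint and the disks $\ol{B(x_i,r_i)}$ cover $G_M$. Then
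\[ \sum_i\big(\diam\Phi(\ol{B(x_i,r_i)})\big)^2\le4M^3\nu(O)\le4M^3\eps . \]
Hence $\Phi(G_M)$ is also $\CH^2$-null.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:degree}}

Let $h$ be an orientation-preserving homeomorphism from one circle in $\C$ to another which has no fixed points. Its \emph{index} is the winding number about $0$ of $h(z)-z$ as $z$ goes once counterclockwise around the first circle. We will use the following fact.

\begin{lemma}[{\cite[Lemma~2.2]{HS}}]\label{lem:index}
The index of $h$ is non-negative. It is equal to $1$ if one of the two circles lies strictly inside the other.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:degree}(i)]
Extend $f$ and $g$ to $\wh\C$, and let $B_k=f(D_k)$ and $B_k'=g(D_k)$ for $k\ge0$. Fix distinct $a,b\ge1$. Choose a M\"obius transformation $T$ so that $T(B_a)$ is a disk centered at $0$ and $T(B_b)$ is the complement of an open disk centered at $0$. Choose $T'$ in the same way for $B_a'$ and $B_b'$. Let $\mathcal A$ be the closed round annulus between $T(B_a)$ and $T(B_b)$. On $\mathcal A$, define
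\[ F=T'\circ g\circ f^{-1}\circ T^{-1}\qquad\text{and}\qquad G(z)=F(z)/z . \]
Let $Y=T(f(S))$. The set $G(Y)$ is a Lipschitz image of $\{(f(x),g(x)):x\in S\}$, so it has zero area.

Fix $\lambda\in\C\setminus(G(Y)\cup\{0\})$. The map $F$ preserves orientation and takes $\mathcal A$ to another round annulus centered at $0$, with inner circle going to inner circle. On each boundary circle of $\mathcal A$, the function $G$ therefore has constant modulus and winding number zero about $0$. Hence it has winding number zero about $\lambda$ as well, and the degree of $G-\lambda$ on $\mathcal A$ is zero.

The zeros of $G-\lambda$ form a compact set which misses $Y$. They are thus contained in the interiors of finitely many of the disks $T(B_k)$, $k\ge0$, $k\ne a,b$. These disks do not contain $0$. So the degree of $G-\lambda$ on $T(B_k)$ is the winding number of $F(z)-\lambda z$ along its boundary, which is the index of the homeomorphism
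\[ w\mapsto F(w/\lambda)\qquad\text{from }\lambda T(\partial B_k)\text{ to }T'(\partial B_k'). \]
These indices are non-negative by Lemma~\ref{lem:index}, and they add up to zero. Therefore all of them vanish.

Write $T(B_0)=\ol{B(c,r)}$ and $T'(B_0')=\ol{B(c',r')}$. Suppose that $r/|c|\ne r'/|c'|$. Then for all $\lambda$ near $c'/c$, one of the circles $\lambda T(\partial B_0)$ and $T'(\partial B_0')$ lies strictly inside the other. We can choose such a $\lambda$ outside of $G(Y)$, and then the index for $k=0$ is $1$. This is a contradiction, so $r/|c|=r'/|c'|$.

The map $z\mapsto r/(T(z)-c)$ is an automorphism which takes $T^{-1}(\infty)$ to $0$ and $T^{-1}(0)$ to $-r/c$. We have thus shown that the hyperbolic distance in $\D$ between $T^{-1}(0)\in B_a$ and $T^{-1}(\infty)\in B_b$ is equal to the distance between $T'^{-1}(0)\in B_a'$ and $T'^{-1}(\infty)\in B_b'$.

Since $S$ has empty interior, each of its points is the limit of a sequence of distinct holes. Let $D_a$ and $D_b$ tend to distinct points $x,y\in S\cap\D$. We find that the hyperbolic distance between $f(x)$ and $f(y)$ is equal to that between $g(x)$ and $g(y)$. An isometry between subsets of the hyperbolic plane extends to the whole plane, so $g=m\circ f$ on $S\cap\D$ for some hyperbolic isometry $m$. This isometry takes $\partial B_1$ to $\partial B_1'$ preserving orientation, so it is an automorphism. By continuity, $g=m\circ f$ on $S$.
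\end{proof}

The second part is a variant of the classical fact that a function which is continuous on the sphere and holomorphic off a compact set takes all of its values on that set.

\begin{proof}[Proof of Proposition~\ref{prop:degree}(ii)]
Fix $q\in\D\setminus K$, and suppose first that $q=\varphi(q)=0$. The function $G(z)=\varphi(z)/z$ is continuous on $\ol\D$ and holomorphic on $\D\setminus K$. The set $G(K)$ is a Lipschitz image of the graph of $\varphi$ over $K$, so it has zero area. On $\partial\D$, the function $G$ has modulus $1$ and winding number zero about $0$. So for $\lambda\notin G(K)$ the degree of $G-\lambda$ on $\D$ is zero. All zeros of $G-\lambda$ lie in $\D\setminus K$, where they have positive degree, and hence there are none. Thus $G(\D\setminus K)\subseteq G(K)$. By the open mapping theorem, $G$ is constant on each component $U$ of $\D\setminus K$.

For general $q$, we apply this after composing with automorphisms which take $q$ and $\varphi(q)$ to $0$. We find that $\varphi|_U$ is the restriction of a M\"obius transformation $T_U$ and that $T_U(q)=\varphi(q)$. The map $T_U$ is determined by $\varphi|_U$, so it does not depend on $q$. Hence $\varphi=T_U$ on $\D\setminus K$, which is dense in $\ol\D$.
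\end{proof}

We remark that part (ii) also gives a short proof of the main theorem of \cite{MMQ} for homeomorphisms of the closed domain. Indeed, an $\SLE_\kappa$ curve with $\kappa<8$ has locally finite $p$-variation for some $p<2$ \cite{FT}. If $\eta$ and $\varphi\circ\eta$ are both such curves up to a time change, then the graph of $\varphi$ over $\eta$ is $\CH^2$-null.

\section{Checking the hypotheses for CLE}\label{sec:cle}

Fix $\kappa\in(8/3,4]$. Constants in this section may depend on $\kappa$. The Brownian loop measure \cite{LW} is
\begin{equation}\label{eq:mu}
\mu=\int_\C\int_0^\infty\frac1{2\pi t^2}\,\p\big[w+\sqrt t\,\beta\in\cdot\,\big]\,dt\,dw,
\end{equation}
where $\beta$ is a planar Brownian bridge of duration $1$ from $0$ to $0$, and loops are viewed without root or parameterization. It is invariant under translation and scaling. Let $\CL$ be a Poisson process of loops with intensity $c\mu$, and let $\CL(V)$ consist of the loops of $\CL$ which are contained in $V$. A \emph{chain} is a finite sequence of loops in which consecutive loops intersect. The \emph{clusters} of $\CL(V)$ are its equivalence classes under connection by chains. The \emph{filling} of a compact set is the complement of its unbounded complementary component, and its \emph{outer boundary} is the boundary of its filling.

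Sheffield and Werner \cite{SW} proved that for a suitable $c=c(\kappa)>0$ the following hold.
\begin{enumerate}[(L1)]
\item Let $V$ be a bounded convex domain. The fillings of the closures of the outermost clusters of $\CL(V)$ are a.s.\ disjoint closed Jordan domains in $V$, and their boundaries form a $\CLE_\kappa$ in $V$. We call them the \emph{holes of $V$}. Every loop of $\CL(V)$ lies in one of them.
\item For every $\eps>0$, with positive probability all clusters of $\CL(\D)$ have diameter at most $\eps$ \cite[Section~9]{SW}.
\end{enumerate}
A hole has the same diameter as its cluster, and its boundary is contained in the closure of the cluster. If $V\subseteq\D$, then each hole of $V$ is contained in a hole of $\D$. Consequently, a hole of $\D$ which is contained in $V$ is also a hole of $V$. We let $D_1,D_2,\ldots$ be the holes of $\D$ and $S$ the corresponding carpet.

\subsection{Hypothesis H1}

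Every fixed point of $\D$ is a.s.\ surrounded by a loop of $\CL(\D)$, so $S$ a.s.\ has zero area. The square-summability of the diameters is due to Rohde and Werness (see \cite{Nta23}). We need a uniform version, so we give a proof. Let $Z(V)$ be the sum of the squared diameters of the holes of $V$, with $Z(\emptyset)=0$.

\begin{lemma}\label{lem:Z}
There is a constant $C$ such that $\E[Z(V)]\le C(\diam V)^2$ for every bounded convex domain $V$.
\end{lemma}

\begin{proof}
Let $R=\diam V$ and fix $\eps\le R$. For $z\in\eps\Z^2$, let $X_z$ be the number of holes of $V$ which meet $B(z,\eps)$ and have diameter in $[\eps,2\eps)$. Each of these lies in $B(z,3\eps)$ and contains a chain of diameter larger than $\eps/2$. So $X_z\le Y_z$, where $Y_z$ is the largest number of chains in $\CL(B(z,3\eps))$ of diameter larger than $\eps/2$, no two of which share a loop. By (L2) and scaling, $\p[Y_z\ge1]$ is a constant $q<1$. The BK inequality for Poisson processes \cite{vdB} gives $\p[Y_z\ge n]\le q^n$. (One applies it to the loops of diameter at least $\delta$ and lets $\delta\to0$.) Hence $\E[Y_z]\le C$.

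Moreover, $X_z=0$ if some loop of $\CL(V\setminus\ol{B(z,3\eps)})$ surrounds $z$, and these loops are independent of $Y_z$. Let $d(z)=\dist(z,\C\setminus V)$. Each dyadic annulus about $z$ between the radii $4\eps$ and $d(z)$ contains a loop which surrounds $z$, independently and with a fixed positive probability. So there exists $\alpha\in(0,1)$ such that
\[ \E[X_z]\le C\min\big(1,(\eps/d(z))^\alpha\big). \]
By convexity, for $t\ge\eps$ there are at most $CRt/\eps^2$ points $z\in\eps\Z^2$ within distance $t$ of $\partial V$. Summing over $z$, we see that the expected number of holes with diameter in $[\eps,2\eps)$ is at most $C(R/\eps)^{2-\alpha}$. We multiply by $4\eps^2$ and sum over $\eps=2^{-j}R$, $j\ge0$.
\end{proof}

\subsection{Hypothesis H2}

We will bound $\CE(x,r)$ by two terms. The first depends only on loops contained in an annulus, and so is independent across scales. The second counts loops which reach the annulus from other scales. A Brownian loop can cross many scales at little cost, so it is important to count only those crossings which are made by its outer boundary.

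Let $\delta=1/100$. For $z\in\C$ and $r>0$, set
\[ A'=\{w:r/2\le|w-z|\le5r\},\qquad A''=\{w:r/4<|w-z|<6r\}. \]
Cover $A'$ by a bounded number of disks $B(w_a,\delta r)$ with $w_a\in A'$, and let $V_a=\D\cap B(w_a,10\delta r)\subseteq A''$. Define
\[ W(z,r)=r^{-2}\sum_aZ(V_a). \]
Let $N(z,r)$ be the number of loops of $\CL(\D)$ with diameter larger than $\delta r$ whose outer boundary meets $B(z,6r)$.

\begin{lemma}\label{lem:local}
If $|x-z|\le r/2$, then $\CE(x,r)\le1+N(z,r)+CW(z,r)$.
\end{lemma}

\begin{proof}
We have $A(x,r)\subseteq A'$. A hole of $\D$ which meets $A'$ and has diameter at most $4\delta r$ is contained in some $V_a$, and so is a hole of $V_a$. These holes contribute at most $W(z,r)$ to $\CE(x,r)$. Each of the other holes contributes at most $1$, so it suffices to count them. At most one hole contains $A'$.

Let $D$ be a hole which meets $A'$, does not contain it, and has diameter larger than $4\delta r$. Then $\partial D$ meets $A'$, so the cluster of $D$ has a loop which meets some $B(w_a,\delta r)$. The cluster is not contained in $B(w_a,2\delta r)$. Follow a chain from this loop up to the first loop which is not contained in $B(w_a,2\delta r)$. All loops of this chain meet $B(w_a,2\delta r)$.

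If they all have diameter at most $\delta r$, then the chain lies in $V_a$ and has diameter at least $\delta r$. So $D$ contains a hole of $V_a$ of diameter at least $\delta r$. This happens for at most $\delta^{-2}W(z,r)$ holes $D$.

Otherwise, $D$ contains a loop of diameter larger than $\delta r$ which meets $A''$. The filling of this loop lies in $D$ and so does not contain $A''$. Its outer boundary therefore meets $A''$. This happens for at most $N(z,r)$ holes $D$.
\end{proof}

The following estimate is a standard consequence of the positivity of the Brownian disconnection exponent.

\begin{lemma}\label{lem:frontier}
There exist $C,\alpha>0$ such that the following holds for all $z\in\C$, $R>0$ and $\eps\in(0,1000]$. The $\mu$-measure of the set of loops with diameter in $[R,2R)$ whose outer boundary meets $B(z,\eps R)$ is at most $C\eps^\alpha$.
\end{lemma}

\begin{proof}
We may take $z=0$ and $R=1$. Let $\Delta=\diam\beta$, and let $v(s)$ be the area of the $s$-neighborhood of the outer boundary of $\beta$. Integrating first over $w$ in \eqref{eq:mu}, the measure in question is
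\[ \E\int_{\Delta^{-2}}^{4\Delta^{-2}}v(\eps/\sqrt t)\,\frac{dt}{2\pi t}\le\E[v(\eps\Delta)]. \]
We have $v(\eps\Delta)\le v(\sqrt\eps)+C\Delta^2\mathbf 1_{\Delta>\eps^{-1/2}}$, and $\Delta$ has Gaussian tails. So it suffices to show that $\E[v(s)]\le Cs^{\alpha'}$ for small $s$ and some $\alpha'>0$.

If $w$ is within distance $s$ of the outer boundary of $\beta$, then $\beta$ hits $B(w,s)$ and its filling does not contain $B(w,s)$. The law of $\beta$, viewed modulo translation, is invariant under cyclic shifts of time. Splitting $[0,1]$ into quarters, we get
\[ \E[v(s)]\le4\int_\C\p\big[\beta[0,\tfrac14]\text{ hits }B(w,s),\text{ the filling of }\beta[0,\tfrac12]\text{ does not contain }B(w,s)\big]\,dw. \]
The law of $\beta|_{[0,1/2]}$ has density at most $2$ with respect to that of Brownian motion, so we may replace the bridge by a Brownian motion. After it first hits $\ol{B(w,s)}$, the Brownian motion exits $B(w,\sqrt s)$ within time $1/4$, except on an event of probability $O(s)$. In each dyadic annulus about $w$ between the radii $s$ and $\sqrt s$, it has a fixed positive conditional probability of making a closed loop around $w$. By the strong Markov property, the integrand is at most $Cs^{\alpha'}$ times the probability that Brownian motion hits $\ol{B(w,s)}$ by time $1/4$. The integral of the latter over $w$ is bounded uniformly in $s\le1$.
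\end{proof}

\begin{proposition}\label{prop:H2}
There is a deterministic constant $M$ such that the following holds a.s. For all large $n$ and all $x\in\ol\D$, at least $n/2$ of the indices $j\in\{5,10,\ldots,5n\}$ satisfy $\CE(x,2^{-j})\le M$. In particular, $S$ a.s.\ satisfies H2.
\end{proposition}

\begin{proof}
Fix $z\in\C$ and let $J=\{5,10,\ldots,5n\}$. The annuli $A''$ which correspond to the radii $r=2^{-j}$, $j\in J$, are disjoint. So the variables $W(z,2^{-j})$, $j\in J$, are independent, and by Lemma~\ref{lem:Z} their means are bounded by a constant. If $M_1$ is large enough, then
\begin{equation}\label{eq:W}
\p\big[\#\{j\in J:W(z,2^{-j})>M_1\}\ge n/4\big]\le2^n(C/M_1)^{n/4}\le2^{-11n}.
\end{equation}

Next, write $\sum_{j\in J}N(z,2^{-j})=\sum_{\ell\in\CL(\D)}n_\ell$, where $n_\ell$ is the number of $j\in J$ for which the loop $\ell$ is counted. Suppose that $\diam\ell\in[2^{-i},2^{-i+1})$, so that $i\ge0$. Then $\ell$ can only be counted for $j\ge i-7$. If $n_\ell\ge m\ge1$, it follows that $i\le5n+7$ and that the outer boundary of $\ell$ meets $B(z,6\cdot2^{8-m}\cdot2^{-i})$. By Lemma~\ref{lem:frontier},
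\[ \mu\{\ell\subseteq\D:n_\ell\ge m\}\le Cn2^{-\alpha m}. \]
Fix $\lambda>0$ with $e^\lambda<2^\alpha$. Campbell's formula gives
\[ \E\Big[\exp\Big(\lambda\sum_{j\in J}N(z,2^{-j})\Big)\Big]=\exp\Big(c\int_{\ell\subseteq\D}(e^{\lambda n_\ell}-1)\,d\mu(\ell)\Big)\le e^{Cn}. \]
So if $M_2$ is large enough, then
\begin{equation}\label{eq:N}
\p\Big[\sum_{j\in J}N(z,2^{-j})>M_2n\Big]\le2^{-11n}.
\end{equation}

The constants $M_1,M_2$ do not depend on $z$ or $n$. There are $O(2^{10n})$ points in $2^{-5n-1}\Z^2\cap B(0,2)$. By the Borel-Cantelli lemma, it is a.s.\ true for all large $n$ that neither of the events in \eqref{eq:W} and \eqref{eq:N} occurs at any of these points. For each such point $z$, at least $n/2$ of the indices $j\in J$ then satisfy both $W(z,2^{-j})\le M_1$ and $N(z,2^{-j})\le4M_2$. Every $x\in\ol\D$ is within distance $2^{-5n-1}$ of such a point, so Lemma~\ref{lem:local} gives the result with $M=1+4M_2+CM_1$.
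\end{proof}

\subsection{Hypothesis H3}

By \cite{She09,SW}, the loops of a $\CLE_\kappa$ are traced one at a time by a branching $\SLE_\kappa(\kappa-6)$ exploration. At any stopping time at which a loop has been partly traced, the rest of the loop is conditionally a chordal $\SLE_\kappa$ in the unexplored domain, targeted at the starting point of the loop. We apply this at a countable family of stopping times. It follows that each point of each loop, other than its starting point, is interior to a subarc which is a conformal image of a compact subarc of a chordal $\SLE_\kappa$ in $\D$, not containing the endpoints of that $\SLE_\kappa$.

Werness \cite{Wer} proved that for $\kappa\le4$, chordal $\SLE_\kappa$ in $\D$ a.s.\ has a parameterization which is H\"older continuous of any given order less than $1/(1+\kappa/8)$. It therefore has finite $p$-variation for every $p>1+\kappa/8$. Conformal maps are Lipschitz on compact sets and $1+\kappa/8\le3/2$, so $S$ a.s.\ satisfies H3.

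\begin{proof}[Proof of Theorems~\ref{thm:unif} and~\ref{thm:weld}]
We have shown that a $\CLE_\kappa$ carpet a.s.\ satisfies H1, H2 and H3. These are properties of a single carpet, so in any coupling they a.s.\ hold for both $S$ and $\wt S$. Both theorems now follow from Theorem~\ref{thm:general}.
\end{proof}

\end{document}
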